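\documentclass{amsart}
\usepackage{fullpage,mathpazo,amsmath,amssymb,amsthm,booktabs,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sg}[1]{^{\langle #1\rangle}}

\title{Data-dependent feature maps, Lipschitz-free spaces, and nearest neighbors of persistence diagrams}
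\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Persistence diagrams are compared using the $1$-Wasserstein distance, but they are usually analyzed after being mapped into a Hilbert space. The best known maps lose a logarithmic factor, and for embeddings of planar transport into $L_1$ this loss is unavoidable. We show that it can be reduced exponentially when the feature map is allowed to depend on the distribution of the data. For every probability measure on diagrams with at most $n$ points, we construct an explicit map into Euclidean space whose squared distances dominate the Wasserstein distance on average, and exceed it by a factor of at most $O(\log\log n)$ on every pair. The same bound holds for discrete paths of diagrams and for the earth mover's distance in any fixed dimension. The construction splits an element of the Lipschitz-free space into a \emph{diffuse} part, encoded by a regularized optimal flow, and a \emph{concentrated} part, encoded by a maximal function. As an application, we obtain near neighbor search for persistence diagrams and for the planar earth mover's distance with almost linear space, sublinear query time, and approximation factor $O(\log\log n)$. To our knowledge, the best factor previously attained in polynomial space was the $O(\log n)$ of the quadtree methods of 2002--2003.
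\end{abstract}

\maketitle

\section{Introduction}

A topological analysis of a large data set rarely ends with one persistence diagram. A simulation or a recording produces a diagram at every time step, and one then wants to cluster these diagrams, regress on them, or find the stored diagram that most resembles a new one. The Wasserstein distance says which diagrams are alike. Most efficient methods for such tasks, however, expect vectors in a Hilbert space.

Giusti and Lee~\cite{GL}, and independently Bubenik and Elchesen~\cite{BE}, showed that diagrams with the $1$-Wasserstein distance lie isometrically in a Banach space, the \emph{Lipschitz-free space} of a half-plane with its boundary collapsed. For computation, Giusti and Lee pass from this space to a Hilbert space by their moment map, which is stable and injective on bounded diagrams. Injectivity does not say how far apart the features of two distant diagrams are. This leaves a basic question: how much of the Wasserstein geometry can a computable Hilbert space feature map retain?

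The standard answer comes from quadtrees~\cite{Cha,IT}. One treats each dyadic scale separately and loses a factor equal to the number of scales, which is about $\log n$. For embeddings of the planar earth mover's distance into $L_1$, this is now known to be optimal~\cite{GO}. In practice, though, the data are available before the features are chosen. We show that in this situation one need only lose the \emph{logarithm} of the number of scales.

The idea is to average the optimal flows of the data and spread the result over all $N$ scales. This gives a weight $w$ whose mass is of order $N$. On flows bounded by a power of $N$ times $w$, the $L_1$ norm is comparable to a weighted $L_p$ norm with $p-1\approx 1/\log N$, and we can use the convexity of $L_p$. Where a flow exceeds this bound, it does something that few other data points do in the same place, so its location alone tells it apart from them.

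\subsection{Contributions and Outline}

We define average distortion in Section~\ref{sec:feature} and introduce the relevant spaces in Section~\ref{sec:spaces}. Section~\ref{sec:decomp} proves the decomposition into diffuse and concentrated parts, and Section~\ref{sec:torus} turns it into a feature map on a discrete torus. We return to diagrams in Section~\ref{sec:diagrams} and treat the search problem in Section~\ref{sec:search}. The results are as follows.

\begin{itemize}
\item Every distribution on diagrams with at most $n$ points admits an explicit feature map of average distortion $O(\log\log n)$ (Theorem~\ref{thm:main}). Nothing is assumed about the location or the persistence of the points. The same holds for the earth mover's distance on $n$-point sets in $\R^d$, and on arbitrary measures on the grid $\{1,\dots,n\}^d$, for fixed $d$.

\item The bound extends to discrete paths of diagrams with the $1$-variation distance, and does not depend on the number of time steps (Corollary~\ref{cor:paths}).

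\item These spaces satisfy a Poincar\'e inequality on every graph, with constant $O(\log\log n)$ divided by the spectral gap. Consequently, representing an expander on $m$ vertices with distortion $D$ requires diagrams with $\exp(m^{c/D})$ points (Corollary~\ref{cor:gap}).

\item A collection of $m$ diagrams can be stored in space $O_\epsilon(m^{1+\epsilon}n^{O(1)})$ so that near neighbor queries take time $O_\epsilon(m^{\epsilon}n^{O(1)})$, with approximation factor $O(\epsilon^{-2}\log\log n)$ (Theorem~\ref{thm:search}). The same holds for the earth mover's distance in any fixed dimension.
\end{itemize}

\begin{remark}
We prove no matching lower bound, and we do not know whether $\log\log n$ can be replaced by a constant for persistence diagrams. The polynomials in $n$ have large degree, so the data structure is a theoretical one.
\end{remark}

\subsection{Previous and Related Work}

Obstructions to embedding diagrams into Hilbert space were found by Carri\`ere and Bauer~\cite{CB}, Bubenik and Wagner~\cite{BW}, and Wagner~\cite{Wag}. Persistence landscapes provide $1$-Lipschitz embeddings~\cite{Bub}. For the earth mover's distance on the $n\times n$ grid, the $L_1$ embeddings of Charikar~\cite{Cha} and Indyk and Thaper~\cite{IT} have distortion $O(\log n)$, and Chen and Wang~\cite{CW} adapted them to diagrams. Naor and Schechtman~\cite{NS} proved a lower bound of order $\sqrt{\log n}$. Gartland and Ostrovskii~\cite{GO} raised it to the sharp order $\log n$; see~\cite{GORY} for higher dimensions. Andoni, Krauthgamer and Razenshteyn~\cite{AKR} showed that the square root of this distance does not embed into Hilbert space with bounded distortion either.\medskip

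Average distortion was introduced by Rabinovich~\cite{Rab}. Naor's average John theorem~\cite{Naor} gives, in the normalization used here, the bound $O(\log k)$ for every $k$-dimensional normed space. Andoni, Naor, Nikolov, Razenshteyn and Waingarten~\cite{ANNRW1,ANNRW2} connected such estimates with near neighbor search. For transport on the grid these general results give $O(\log n)$ again. Jayaram, Waingarten and Zhang~\cite{JWZ} used data-dependent hashing to reach a nearly logarithmic factor for the earth mover's distance in high dimensions. The sketches of~\cite{ADIW} achieve a constant factor in the plane, but their size is a power of $n$, and the search structures they yield have superpolynomial size.\medskip

Several of our tools are borrowed. The decomposition in Section~\ref{sec:decomp} is a weighted, dual form of the Calder\'on--Zygmund decomposition of a Sobolev function~\cite{Aus}. Bourgain~\cite{Bou} used such decompositions for interpolation. The splitting of tripled cubes into nested families is from~\cite{LN}. Mazur maps were used to transfer Poincar\'e inequalities by Matou\v{s}ek~\cite{Mat}, and were combined with convex minimization in~\cite{ANNRW2}. The passage from an efficient average embedding to a search tree follows~\cite{ANNRW1} and Kush, Nikolov and Tang~\cite{KNT}; we include a direct proof. The new ingredients are the data-dependent weight, and the two feature maps that pay only for the logarithm of its size.

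\section{Feature Maps}\label{sec:feature}

Let $(X,\varrho)$ be a separable metric space and let $\pi$ be a Borel probability measure on $X$ with finite first moment. We regard $\pi$ as the distribution of the data. Under the symbol $\E$, the letters $\mu$ and $\nu$ denote independent samples from $\pi$.

\begin{definition}\label{def:avg}
A map $\Phi$ from $X$ to a Hilbert space has \emph{average distortion $D$ with respect to $\pi$} if
\begin{enumerate}
\item $\|\Phi(\mu)-\Phi(\nu)\|^2\le D\,\varrho(\mu,\nu)$ for all $\mu,\nu\in X$; and
\item $\E\|\Phi(\mu)-\Phi(\nu)\|^2\ge \E\,\varrho(\mu,\nu)$.
\end{enumerate}
\end{definition}

The first condition is a stability property. It applies to all of $X$, including points that were not seen when $\Phi$ was built. In the terminology of~\cite{Naor}, the metric $\sqrt{\varrho}$ embeds with quadratic average distortion $\sqrt D$. The squares are needed for persistence diagrams.

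\begin{example}
Fix $n$ widely separated points at distance $1$ from the diagonal. Their subsets are diagrams that form an isometric copy of the Hamming cube. For the uniform measure on this cube, the mean distance is $n/2$. By the Poincar\'e inequality of the cube, every $1$-Lipschitz map $\Phi$ into a Hilbert space has $\E\|\Phi(\mu)-\Phi(\nu)\|\le\sqrt{n/2}$. Thus Lipschitz feature maps lose a factor of order $\sqrt n$ even on average.
\end{example}

\section{Persistence Diagrams and Flows}\label{sec:spaces}

We fix the dimension $d$. The letters $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line. Any further dependence is shown by a subscript. We assume $n\ge16$, so that $\log\log n\ge1$.

\subsection{Three Spaces of Measures}

For a finitely supported signed measure $\mu$ of total mass zero on a metric space $M$, let
\[
\|\mu\|=\sup\{\langle f,\mu\rangle : f\colon M\to\R \text{ is $1$-Lipschitz}\}.
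\]
The completion under this norm is the \emph{Lipschitz-free space} $\cF(M)$~\cite{Wea}. We use two standard facts. The norm does not change if $M$ is replaced by a subset containing the support of $\mu$. If $\mu=\sum_{j\le k}(\delta_{u_j}-\delta_{u'_j})$, then $\|\mu\|$ is the least cost of a perfect matching between the $u_j$ and the $u_j'$.

We write $X_n$ for any of the following metric spaces.
\begin{enumerate}
\item The space $\cD_n$ of \emph{virtual persistence diagrams} $\sum_j\pm\delta_{z_j}$ with at most $n$ terms, where the $z_j$ lie above the diagonal of $\R^2$. Its norm is the supremum of $\langle f,\mu\rangle$ over the $1$-Lipschitz functions on the half-plane that vanish on the diagonal. On ordinary diagrams, where all signs are positive, this gives the partial $1$-Wasserstein distance~\cite{GL,BE}.
\item The set $\cZ_n\subset\cF(\R^d)$ of sums of at most $n$ dipoles $\delta_u-\delta_{u'}$. It contains the $n$-point multisets with the earth mover's distance, through $\mu\mapsto\mu-n\delta_0$.
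\item The normed space $\cG_n=\cF(\{1,\dots,n\}^d)$. It contains the probability measures on the grid, after subtracting a fixed one.
\end{enumerate}

\begin{lemma}\label{lem:reflect}
Let $z^*$ be the reflection of $z$ in the diagonal. The linear map $\delta_z\mapsto\delta_z-\delta_{z^*}$ sends $\cD_n$ into $\cZ_n\subset\cF(\R^2)$ and multiplies Euclidean transport distances by $2$.
\end{lemma}
\begin{proof}
A $1$-Lipschitz function on the half-plane that vanishes on the diagonal has a $1$-Lipschitz odd extension to the plane. Conversely, if $f$ is $1$-Lipschitz on the plane, then $\frac12(f(z)-f(z^*))$ is $1$-Lipschitz and vanishes on the diagonal.
\end{proof}

Our theorems pass to subsets, and a change of norm on $\R^d$ affects only their constants. In the proofs we therefore consider only $\cZ_n$ and $\cG_n$, with the $\ell_1$ norm on $\R^d$.

\subsection{Flows on a Discrete Torus}

Let $N\ge2$, let $\ell=3\cdot2^N$, and let $\T=(\Z/\ell\Z)^d$ with its graph metric. The unit ball of $\cF(\T)$ is denoted by $\bB$. The symbols $|x-y|$ and $\dist$ refer to the $\ell_\infty$ distance on $\T$. For $g\colon\T\to\R$ and $B\subset\T$, we write $g(B)$ for the sum of $g$ over $B$, and $g_B$ for its mean.

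Put $\nabla_if(x)=f(x+e_i)-f(x)$ and $|\nabla f|(x)=\sum_i|\nabla_if(x)|$. The Lipschitz constant of $f$ is $\|\nabla f\|_\infty=\max_{x,i}|\nabla_if(x)|$. A \emph{flow} is a family of real numbers $A=(A_i(x))$, one for each edge. We set $|A|(x)=\sum_i|A_i(x)|$ and $\|A\|_1=|A|(\T)$. If $\nabla^*$ is the adjoint of $\nabla$, then linear programming duality gives
\[
\|\mu\|=\min\{\|A\|_1:\nabla^*A=\mu\}.
\]
For each $\mu$ we fix a minimizer $F_\mu$, depending measurably on $\mu$; for example, take the one of least Euclidean norm.\medskip

\paragraph{Boxes}
A \emph{dyadic cube} of side $s=2^k$, with $0\le k\le N$, is a set $Q=sj+\{0,\dots,s-1\}^d$ with $j\in\Z^d$. Its triple $3Q=\{x:\dist(x,Q)\le s\}$ is called a \emph{box}. The largest boxes are equal to $\T$.

\begin{lemma}\label{lem:boxes}
The boxes have the following properties.
\begin{enumerate}
\item Each point lies in at most $3^d(N+1)$ boxes.
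\item Each set of diameter at most $r$, where $r\ge1$, lies in a box of side at most $6r$.
\item The boxes can be divided into $3^d$ families, in each of which any two boxes are nested or disjoint.
\item If $B$ is a box of side $b$ and $V,V'\subset B$ are nonempty, then
\[
|f_V-f_{V'}|\le\frac{|B|^2}{|V||V'|}\;b\;|\nabla f|_B .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Each point lies in at most $3^d$ boxes of each size, which gives (1). For (2), triple a dyadic cube that meets the set and whose side is the least power of two that is at least $\min(r,2^N)$.

For (3), classify boxes by the residues modulo $3$ of the coordinates of their lowest corner. In one coordinate, the left endpoints for given $s$ and given residue form one class modulo $3s$. This class contains the corresponding class for $2s$. Each family thus consists of nested tilings of $\T$.

For (4), join $x,y\in B$ by changing one coordinate at a time. Each edge of $B$ is used by at most $b^{d+1}$ pairs, so $\sum_{x,y\in B}|f(x)-f(y)|\le b^{d+1}|\nabla f|(B)$.
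\end{proof}

\paragraph{Local Seminorms}
A flow may pass through a box in which $\mu$ has no structure of its own. The next quantity sees only the latter.

\begin{definition}
The \emph{local seminorm} of $\mu\in\cF(\T)$ on a box $B$ is
\[
a_B(\mu)=\max\{\langle h,\mu\rangle:\|\nabla h\|_\infty\le1,\ \nabla h(x)=0\text{ for all }x\notin B\}.
\]
\end{definition}

Since $\langle h,\mu\rangle=\langle\nabla h,F_\mu\rangle$, we have
\begin{equation}\label{eq:local}
a_B(\mu)\le|F_\mu|(B).
\end{equation}
In particular, the sum of $a_B(\mu)$ over any family of disjoint boxes is at most $\|\mu\|$.

\section{A Decomposition for the Lipschitz-Free Norm}\label{sec:decomp}

In this section and the next, $\pi$ is a Borel probability measure on $\bB$. Our construction depends on $\pi$ only through one function on $\T$.

\subsection{The Weight of a Distribution}

\begin{definition}
Let $\sigma$ be the function $\E|F_\mu|$ plus the nonnegative constant that makes $\sigma(\T)=1$. The \emph{weight} of $\pi$ is
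\[
w(x)=\sum_{z\in\T}\frac{\sigma(z)}{(1+|x-z|)^d}.
\]
\end{definition}

\begin{lemma}\label{lem:weight}
We have $w\ge\sigma$, $w\ge\ell^{-d}$, and $1\le w(\T)\le CN$. Moreover,
\begin{equation}\label{eq:A1}
w(B)\le CN\,|B|\,w(y)\qquad\text{for every box $B$ and every $y\in B$.}
\end{equation}
\end{lemma}
\begin{proof}
The kernel $k(x)=(1+|x|)^{-d}$ satisfies $k(0)=1$, $k\ge\ell^{-d}$ and $k(\T)\le CN$. This gives the first assertions. By linearity, it is enough to prove \eqref{eq:A1} for $k(\cdot-z)$. Let $B$ have side $b$. If $|y-z|\ge2b$, then $k(x-z)\le2^dk(y-z)$ for all $x\in B$. Otherwise $|B|\,k(y-z)\ge3^{-d}$, and the sum of $k(\cdot-z)$ over $B$ is at most $k(\T)$.
\end{proof}

\subsection{Diffuse and Concentrated Parts}

We now bound the action of $\mu$ by two terms. One comes from a density controlled by $w$, and the other from local seminorms on a set of small weight. The number of scales appears in the pointwise bounds. It does not appear in the total masses, and this is what we will exploit.

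\begin{proposition}\label{prop:cz}
Let $T\ge2\cdot3^d(N+1)$ and $\mu\in\bB$. There are a function $v\ge0$ on $\T$ and a family $\cB_\mu$ of boxes such that
\begin{equation}\label{eq:cz}
\langle f,\mu\rangle\le\sum_{x\in\T}v(x)\,|\nabla f|(x)+C\|\nabla f\|_\infty\sum_{B\in\cB_\mu}a_B(\mu)\qquad\text{for all }f\colon\T\to\R,
\end{equation}
and the following hold.
\begin{enumerate}
\item $v(\T)\le C$ and $v\le CN^2Tw$.
\item Each point lies in at most $C$ boxes of $\cB_\mu$, and $w(\bigcup\cB_\mu)\le CN/T$.
\item $a_B(\mu)\le CNT\,w(B)$ for every $B\in\cB_\mu$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $F=F_\mu$. Call a box $B$ \emph{overloaded} if $|F|(B)>Tw(B)$, and let $U$ be the union of the overloaded boxes. By Lemma~\ref{lem:boxes}(1),
\begin{equation}\label{eq:U}
w(U)\le 3^d(N+1)/T\le\tfrac12 .
\end{equation}
Hence $U\ne\T$, and we may put $\rho(x)=\dist(x,\T\setminus U)$.\medskip

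\emph{Whitney cubes.} Call a dyadic cube of side $s$ \emph{admissible} if $s=1$, or if $\rho\ge8s$ on it. The maximal admissible cubes form a partition $\cW$ of $\T$. No cube of side $2^N$ is admissible. Each $Q\in\cW$, of side $s=s(Q)$, therefore has a parent, and this parent contains a point where $\rho<16s$. It follows that
\[
s(Q)\le1+\rho(x)\le19\,s(Q)\qquad\text{for all }x\in3Q .
\]
If $s(Q)\ge2$, then also $\rho\ge7s(Q)$ on $3Q$, so that $3Q\subset U$.

Thus two cubes of $\cW$ whose triples meet have comparable sides, and each triple meets at most $C$ others. Let $\cB_\mu=\{3Q:Q\in\cW,\ s(Q)\ge2\}$. Together with \eqref{eq:U}, this proves (2).

For each $Q\in\cW$, use Lemma~\ref{lem:boxes}(2) to choose a box $Q^*$ of side at most $Cs(Q)$ that contains a point outside $U$, and contains every triple $3Q'$, $Q'\in\cW$, that meets $3Q$. This box is not overloaded, so
\begin{equation}\label{eq:star}
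|F|(Q^*)\le Tw(Q^*).
\end{equation}
Averaging \eqref{eq:A1} over $y\in3Q$ gives $w(Q^*)\le CNw(3Q)$. With \eqref{eq:local} and \eqref{eq:star}, this proves (3).\medskip

\emph{A partition of unity.} For $Q\in\cW$, put
\[
\theta_Q=\big(1-\dist(\cdot,Q)/s(Q)\big)_+,\qquad \chi_Q=\theta_Q\Big/\sum_{Q'\in\cW}\theta_{Q'} .
\]
The denominator is at least $1$. If $\chi_Q$ is nonzero at one endpoint of an edge, then both endpoints lie in $3Q$. Hence at most $C$ of the functions $\theta_{Q'}$ are nonzero on that edge, and their cubes have sides comparable to $s(Q)$. Therefore $\|\nabla\chi_Q\|_\infty\le C/s(Q)$. Decompose
\[
f=g+\sum_{Q\in\cW}h_Q,\qquad g=\sum_{Q\in\cW}\chi_Qf_Q,\qquad h_Q=\chi_Q\,(f-f_Q).
\]
If $s(Q)=1$, then $\chi_Q$ is supported on the single point of $Q$, and $h_Q=0$. Otherwise $\nabla h_Q$ vanishes outside $3Q$. It is bounded by $C\|\nabla f\|_\infty$, because $|f-f_Q|\le Cs(Q)\|\nabla f\|_\infty$ on $3Q$. So $\langle h_Q,\mu\rangle\le C\|\nabla f\|_\infty a_{3Q}(\mu)$, and these terms give the second sum in \eqref{eq:cz}.\medskip

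\emph{The diffuse part.} Let $x\in Q\in\cW$. Since the $\chi_{Q'}$ sum to $1$,
\[
\nabla_ig(x)=\sum_{Q'\in\cW}\nabla_i\chi_{Q'}(x)\,(f_{Q'}-f_Q).
\]
At most $C$ terms are nonzero. In each of them $x\in3Q'$, so $Q'\subset Q^*$ and $|Q'|\ge c|Q^*|$. Lemma~\ref{lem:boxes}(4) gives $|\nabla_ig(x)|\le C|\nabla f|_{Q^*}$. Consequently,
\[
\langle g,\mu\rangle=\langle\nabla g,F\rangle\le\sum_{y\in\T}v(y)|\nabla f|(y),\qquad\text{where}\quad v=C\sum_{Q\in\cW}\frac{|F|(Q)}{|Q^*|}\,\mathbf 1_{Q^*}.
\]
This proves \eqref{eq:cz}, and $v(\T)=C\|F\|_1\le C$. By \eqref{eq:star} and \eqref{eq:A1}, each term of $v(y)$ is at most $CNTw(y)$. A point $y$ lies in $Q^*$ for at most $C$ cubes $Q$ of each side, so there are at most $CN$ nonzero terms. This proves (1).
\end{proof}

\section{A Feature Map for the Torus}\label{sec:torus}

The decomposition of Proposition~\ref{prop:cz} can change abruptly with $\mu$, so it cannot itself serve as a feature map. In this section we define two stable maps that together record the same information.

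Let $K\ge1$ be a parameter. The constants $C$ below do not depend on $K$. Set
\[
t_0=2\cdot3^d(N+1),\qquad T=KNt_0,\qquad t_1=C_0N^2T,\qquad q=1+\lceil\log t_1\rceil,\qquad p=\frac q{q-1}.
\]
Here $C_0\ge1$ depends only on $d$, and is large enough that Lemma~\ref{lem:weight} and Proposition~\ref{prop:cz} give
\begin{equation}\label{eq:t1}
d\,w(\T)\le t_1,\qquad v\le t_1w,\qquad a_B(\mu)\le t_1w(B)\quad(B\in\cB_\mu).
\end{equation}
Note that $1<p<2$, that $e^{q-1}\ge t_1$, and that $q\le C\log(KN)$.

Our features are functions on the points or on the edges of $\T$. Their norms are taken in $L_2(w)$, where the edge $(x,i)$ has weight $w(x)$. We write $t\sg{\alpha}=\operatorname{sign}(t)|t|^\alpha$.

\subsection{Diffuse Features}

\begin{definition}
For $\mu\in\bB$, the \emph{regularized flow} $A_\mu$ is the unique minimizer of the strictly convex function
\begin{equation}\label{eq:program}
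A\longmapsto\frac1p\sum_{x,i}w(x)\left|\frac{A_i(x)}{w(x)}\right|^p+K\|\mu-\nabla^*A\|.
\end{equation}
The \emph{diffuse feature} of $\mu$ is $y_\mu=(A_\mu/w)\sg{p/2}$.
\end{definition}

\begin{lemma}\label{lem:diffuse}
Let $\mu,\nu\in\bB$.
\begin{enumerate}
\item $\|y_\mu\|^2\le K$ and $\|y_\mu-y_\nu\|^2\le2Kq\,\|\mu-\nu\|$.
\item $\|A_\mu-A_\nu\|_1\le6e\sqrt K\,\|y_\mu-y_\nu\|$.
\item $\|\mu-\nabla^*A_\mu\|\le C/K+C\sum_{B\in\cB_\mu}a_B(\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $u_\mu=A_\mu/w$ and $r_\mu=\mu-\nabla^*A_\mu$. The optimality condition for \eqref{eq:program} provides a function $f_\mu$ with
\[
\|\nabla f_\mu\|_\infty\le K,\qquad\langle f_\mu,r_\mu\rangle=K\|r_\mu\|,\qquad\nabla f_\mu=u_\mu\sg{p-1}.
\]
In particular $\langle\nabla f_\mu,A_\mu\rangle=\sum w|\nabla_if_\mu|^q=\|y_\mu\|^2$, and so
\begin{equation}\label{eq:dual}
K\|r_\mu\|=\langle f_\mu,\mu\rangle-\sum_{x,i}w(x)|\nabla_if_\mu(x)|^q=\langle f_\mu,\mu\rangle-\|y_\mu\|^2 .
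\end{equation}

(1) The first bound follows from \eqref{eq:dual}. For real $a>b$, the Cauchy--Schwarz inequality gives the Stroock--Varopoulos inequality
\[
\big(a\sg{p/2}-b\sg{p/2}\big)^2=\Big(\frac p2\int_b^a|t|^{p/2-1}dt\Big)^2\le\frac{p^2}{4(p-1)}(a-b)\big(a\sg{p-1}-b\sg{p-1}\big).
\]
The constant is at most $q$. Apply this to $u_\mu$ and $u_\nu$ on each edge, and sum against $w$, to get
\[
\|y_\mu-y_\nu\|^2\le q\,\langle\nabla f_\mu-\nabla f_\nu,A_\mu-A_\nu\rangle
=q\,\langle f_\mu-f_\nu,\mu-\nu\rangle-q\,\langle f_\mu-f_\nu,r_\mu-r_\nu\rangle .
\]
The last pairing is nonnegative, because $\langle f_\nu,r_\mu\rangle\le K\|r_\mu\|=\langle f_\mu,r_\mu\rangle$, and likewise with $\mu$ and $\nu$ exchanged. The preceding pairing is at most $2K\|\mu-\nu\|$.

(2) We have $u_\mu=y_\mu\sg{2-2/q}$. For $b\ge0$ we have $b^{1-2/q}\le e(b+t_1^{-1/2})$, as one sees by comparing $b$ with $t_1^{-1/2}$ and using $t_1^{1/q}\le e$. By the mean value theorem,
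\[
|u_\mu-u_\nu|\le2e\,|y_\mu-y_\nu|\,\big(|y_\mu|+|y_\nu|+t_1^{-1/2}\big)
\]
on each edge. Sum against $w$ and apply Cauchy--Schwarz. By (1) and \eqref{eq:t1}, the last factor has norm at most $2\sqrt K+1\le3\sqrt K$.

(3) Insert \eqref{eq:cz} into \eqref{eq:dual}. This gives
\[
K\|r_\mu\|\le\sum_{x,i}\Big(v(x)|\nabla_if_\mu(x)|-w(x)|\nabla_if_\mu(x)|^q\Big)+CK\sum_{B\in\cB_\mu}a_B(\mu).
\]
If $|\nabla_if_\mu(x)|\ge e$, then $w|\nabla_if_\mu|^{q-1}\ge t_1w\ge v$ at $x$, so the corresponding term of the first sum is at most zero. Every other term is at most $e\,v(x)$. The first sum is therefore at most $ed\,v(\T)\le C$.
\end{proof}

\subsection{Concentrated Features}

\begin{definition}
For $\mu\in\cF(\T)$, define the maximal function
\[
M_\mu(x)=\max_{B\ni x}\frac{a_B(\mu)}{w(B)},
\]
where $B$ ranges over boxes. Let $\phi(t)=\sqrt{\min\{\max\{t,t_0\},t_1\}}-\sqrt{t_0}$. The \emph{concentrated feature} $z_\mu$ is the radial projection of $\phi(M_\mu)$ onto the unit ball of $L_2(w)$.
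\end{definition}

\begin{lemma}\label{lem:conc}
The concentrated features have the following properties.
\begin{enumerate}
\item $\|z_\mu-z_\nu\|^2\le Cq\,\|\mu-\nu\|$ for all $\mu,\nu\in\bB$.
\item $\sum_{B\in\cB_\mu}a_B(\mu)\le C/K+C\|z_\mu\|^2$ for all $\mu\in\bB$.
\item $\E\|z_\mu\|^2\le2\,\E\|z_\mu-z_\nu\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\eta=\mu-\nu$. The set $\{M_\eta>t\}$ is the union of the boxes with $a_B(\eta)>tw(B)$. In each family of Lemma~\ref{lem:boxes}(3), the maximal such boxes are disjoint. By \eqref{eq:local},
\[
w(\{M_\eta>t\})\le3^d\|\eta\|/t .
\]
Since each $a_B$ is a seminorm, $|M_\mu-M_\nu|\le M_\eta$. Also $|\phi(t)-\phi(t')|^2\le\gamma(|t-t'|)$, where $\gamma(t)=\min\{t^2/t_0,\,t,\,t_1\}$. Hence
\[
\|\phi(M_\mu)-\phi(M_\nu)\|^2\le\int_0^\infty\gamma'(t)\,w(\{M_\eta>t\})\,dt\le3^d\Big(2+\log\frac{t_1}{t_0}\Big)\|\eta\| .
\]
Radial projection onto the unit ball of a Hilbert space does not increase distances.

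(2) Let $B\in\cB_\mu$ and $x\in B$. By \eqref{eq:t1},
\[
\frac{a_B(\mu)}{w(B)}\le\min\{M_\mu(x),t_1\}\le2t_0+2\phi(M_\mu(x))^2 .
\]
Multiply by $w(x)$, and sum over $x\in B$ and $B\in\cB_\mu$. Proposition~\ref{prop:cz}(2) gives
\[
\sum_{B\in\cB_\mu}a_B(\mu)\le Ct_0N/T+C\|\phi(M_\mu)\|^2=C/K+C\|\phi(M_\mu)\|^2 .
\]
The left side is also at most $C$, by \eqref{eq:local} and the bounded overlap of $\cB_\mu$. The claim follows because $\|z_\mu\|=\min\{1,\|\phi(M_\mu)\|\}$.

(3) By \eqref{eq:local}, we have $\E\,a_B(\nu)\le\sigma(B)\le w(B)$ for every box. Markov's inequality and Lemma~\ref{lem:boxes}(1) show that, for each $x$,
\[
\pi\{\nu:z_\nu(x)\ne0\}\le3^d(N+1)/t_0=\tfrac12 .
\]
By independence, $\E|z_\mu(x)-z_\nu(x)|^2\ge\frac12\E\,z_\mu(x)^2$. Now sum against $w$.
\end{proof}

\subsection{The Combined Map}

\begin{theorem}\label{thm:torus}
Let $\delta\in(0,1)$. For every Borel probability measure $\pi$ on $\bB$, there is a map $\Psi\colon\cF(\T)\to\R^{(d+1)\ell^d}$ such that
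\begin{enumerate}
\item $\|\Psi(\mu)\|\le C_\delta$ and $\|\Psi(\mu)-\Psi(\nu)\|^2\le C_\delta\,(\log N)\,\|\mu-\nu\|$ for all $\mu,\nu\in\cF(\T)$; and
\item $\E\|\mu-\nu\|\le\delta+C_\delta\,\E\|\Psi(\mu)-\Psi(\nu)\|$.
\end{enumerate}
\end{theorem}
\begin{proof}
On $\bB$, let $\Psi(\mu)=(y_\mu,z_\mu)$, written in orthonormal coordinates. Extend it to $\cF(\T)$ by composing with the radial retraction onto $\bB$, which is $2$-Lipschitz. For any fixed $K$, the first parts of Lemmas~\ref{lem:diffuse} and~\ref{lem:conc} give (1), with a constant depending on $K$.

For $\mu,\nu\in\bB$, write $\mu-\nu=\nabla^*(A_\mu-A_\nu)+(\mu-\nabla^*A_\mu)-(\nu-\nabla^*A_\nu)$. Lemma~\ref{lem:diffuse}(2),(3) and Lemma~\ref{lem:conc}(2) give
\[
\|\mu-\nu\|\le6e\sqrt K\,\|y_\mu-y_\nu\|+C/K+C\|z_\mu\|^2+C\|z_\nu\|^2 .
\]
Take expectations, and use Lemma~\ref{lem:conc}(3) together with $\|z_\mu-z_\nu\|\le2$. We obtain
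\[
\E\|\mu-\nu\|\le C/K+C\sqrt K\;\E\|\Psi(\mu)-\Psi(\nu)\| .
\]
It remains to choose $K\ge1$ with $C/K\le\delta$.
\end{proof}

\section{Feature Maps for Diagrams and Their Paths}\label{sec:diagrams}

\subsection{Reducing the Number of Scales}

The points of a diagram can interact at arbitrarily many scales. Once the typical distance between diagrams is fixed, only $O(\log n)$ of these scales matter. We remove the fine ones by interpolation and the coarse ones by wrapping around a torus.

\begin{proposition}\label{prop:ball}
Let $X_n$ be $\cZ_n$ or $\cG_n$, let $\delta\in(0,1)$, and let $\pi$ be supported in the ball of radius $R>0$ about $\mu_0\in X_n$. There is a random map $\Psi\colon X_n\to\R^k$, with $k\le C_\delta n^{3d}$, such that
\begin{enumerate}
\item every realization satisfies $\|\Psi(\mu)\|\le C_\delta$ and $\|\Psi(\mu)-\Psi(\nu)\|^2\le C_\delta(\log\log n)\|\mu-\nu\|/R$ on $X_n$; and
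\item $\E\|\mu-\nu\|/(4R)\le\delta+C_\delta\,\E\|\Psi(\mu)-\Psi(\nu)\|$, where the last expectation also averages over $\Psi$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\cG_n$, place the grid isometrically in a torus with $2n\le\ell\le4n$, and apply Theorem~\ref{thm:torus} to the law of $(\mu-\mu_0)/R$.

For $\cZ_n$, dilate $\R^d$ so that $R=\lceil4nd/\delta\rceil$. Take the least $N$ with $\ell\ge288n^2R$. Then $\ell\le C_\delta n^3$ and $\log N\le C_\delta\log\log n$.

Choose $\lambda$ uniformly from $[1,2]$. For $u\in\R^d$, let $\Lambda\delta_u$ be the probability measure on $\T$ given by the multilinear interpolation weights of $\lambda u$ modulo $\ell$. It is supported on the corners of the unit cell containing this point. Extend $\Lambda$ linearly. Changing one coordinate of $\lambda u$ by $t$ within a cell moves mass $|t|$ along edges. Hence $u\mapsto\Lambda\delta_u$ is $2$-Lipschitz, and $\|\Lambda\eta\|\le2\|\eta\|$ for all $\eta$.

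Now let $\eta=\mu-\nu$, with $\mu$ and $\nu$ in the given ball. Then $\|\eta\|\le2R$, and $\eta$ is a sum of at most $2n$ dipoles. Call a pair of atoms $u,u'$ of opposite signs \emph{preserved} if the $\ell_1$ distance between $\lambda u$ and $\lambda u'$ in the continuous torus $(\R/\ell\Z)^d$ is at least $\min\{\|u-u'\|_1,2R\}$.

If $\|u-u'\|_\infty\le\ell/4$, the pair is always preserved. Otherwise some coordinate differs by $t>\ell/4$. The probability that $\lambda t$ lies within $2R$ of $\ell\Z$ is at most
\[
\frac{4R\,(t/\ell+2)}{t}\le\frac{36R}{\ell}.
\]
There are at most $4n^2$ pairs, so all are preserved with probability at least $\frac12$. In that event, every perfect matching of the atoms costs at least $\min\{\|\eta\|,2R\}=\|\eta\|$ in the continuous torus. Interpolation moves each of the at most $4n$ atoms by at most $d$. Therefore the mean of $\|\Lambda\eta\|$ over $\lambda$ is at least $\frac12\|\eta\|-4nd$.

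The map $\mu\mapsto\Lambda(\mu-\mu_0)/(2R)$ is $1/R$-Lipschitz, and it sends the given ball into $\bB$. The mean distance between the images of two samples is at least $\E\|\mu-\nu\|/(4R)-\delta/2$. For each $\lambda$, compose this map with the map of Theorem~\ref{thm:torus} for the image of $\pi$ and the parameter $\delta/2$.
\end{proof}

\subsection{Average Distortion}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X_n$ be $\cD_n$, $\cZ_n$ or $\cG_n$. For every Borel probability measure $\pi$ on $X_n$ with finite first moment, there is a map $\Phi$ from $X_n$ to a Euclidean space of dimension at most $Cn^{3d}$ whose average distortion with respect to $\pi$ is at most $C\log\log n$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:reflect}, we may assume that $X_n$ is $\cZ_n$ or $\cG_n$. Let $\bar r=\E\|\mu-\nu\|$, which we may take to be positive. Choose $\mu_0$ such that $\tau(\mu)=\|\mu-\mu_0\|$ has $\E\,\tau\le\bar r$. Put $R=8\bar r$ and $V=\{\tau\le R\}$, so that $\pi(V)\ge\frac78$.

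Suppose first that $\E[\tau\mathbf 1_{V^c}]\ge\bar r/8$. With probability at least $\frac12$ we have $\tau(\nu)\le2\bar r$. For such $\nu$, and for $\mu\notin V$, we have $(\sqrt{\tau(\mu)}-\sqrt{\tau(\nu)})^2\ge\tau(\mu)/4$. Hence the real-valued map $\Phi=8\sqrt\tau$ has average distortion $64$.

Otherwise, the pairs with a member outside $V$ contribute at most
\[
2\,\E\big[(\tau(\mu)+\tau(\nu))\mathbf 1_{\mu\notin V}\big]\le2\,(\bar r/8+\bar r/8)=\bar r/2
\]
to $\bar r$. The measure $\pi$ conditioned on $V$ thus has mean distance at least $R/16$. Apply Proposition~\ref{prop:ball} to this measure with $\delta=1/128$. For some realization of $\Psi$, the conditional mean of $\|\Psi(\mu)-\Psi(\nu)\|$ is at least $c$. Hence $\E\|\Psi(\mu)-\Psi(\nu)\|^2\ge(7c/8)^2$, and $\Phi=C\sqrt R\,\Psi$ has the required properties.
\end{proof}

\paragraph{Paths of Diagrams}
A \emph{discrete path} is a sequence $\gamma(0),\dots,\gamma(L)$ of diagrams. As in~\cite{GL}, we compare paths in the $1$-variation norm
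\[
\|\gamma\|_{1\text{-var}}=\|\gamma(0)\|+\sum_{t=1}^L\|\gamma(t)-\gamma(t-1)\| .
\]

\begin{corollary}\label{cor:paths}
Every distribution with finite first moment on paths $\{0,\dots,L\}\to\cD_n$ admits a feature map of average distortion at most $C\log\log n$ for the $1$-variation distance. The constant does not depend on $L$.
\end{corollary}
\begin{proof}
The initial point and the increments lie in $\cD_{2n}$. Apply Theorem~\ref{thm:main} to the law of each, and take the orthogonal sum of the resulting maps. Both conditions in Definition~\ref{def:avg} add over the summands.
\end{proof}

\paragraph{Spectral Gaps}
Since Theorem~\ref{thm:main} applies to every distribution, it also restricts which metric spaces can be found among diagrams.

\begin{corollary}\label{cor:gap}
Let $(P_{ij})$ be a finite Markov chain, reversible with respect to $(\pi_i)$, with second largest eigenvalue $\lambda_2<1$. For all choices of $\mu_i\in X_n$,
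\[
\sum_{i,j}\pi_i\pi_j\|\mu_i-\mu_j\|\le\frac{C\log\log n}{1-\lambda_2}\sum_{i,j}\pi_iP_{ij}\|\mu_i-\mu_j\| .
\]
In particular, if a $3$-regular graph on $m$ vertices with spectral gap $\kappa>0$ embeds into $X_n$ with bi-Lipschitz distortion $D$, then $n\ge\exp(m^{c\kappa/D})$.
\end{corollary}
\begin{proof}
For squared distances in a Hilbert space, the inequality holds with constant $1/(1-\lambda_2)$. Apply it to the vectors $\Phi(\mu_i)$, where $\Phi$ is given by Theorem~\ref{thm:main} for the measure $\sum_i\pi_i\delta_{\mu_i}$. The mean distance in a $3$-regular graph is at least $c\log m$, so the second assertion follows.
\end{proof}

The bottleneck distance behaves quite differently: every metric space with $m$ points embeds isometrically into diagrams with $O(m)$ points~\cite{BW}.

\section{Application: Near Neighbor Search}\label{sec:search}

Let $P\subset X_n$ be a set of $m$ points, and let $r>0$ and $\alpha\ge1$. A data structure solves the \emph{$\alpha$-approximate near neighbor problem} if, for every query $\nu\in X_n$ within distance $r$ of $P$, it returns a point of $P$ within distance $\alpha r$ of $\nu$ with probability at least $\frac23$. This is the usual fixed-radius form of approximate nearest neighbor search~\cite{HIM}. We work in the real RAM model with rounding, elementary functions, and uniform and Gaussian samples.

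\subsection{Computing the Features}

Suppose that $\pi$ is uniform on a finite set and that $\delta$ is fixed. The map of Proposition~\ref{prop:ball} is then specified by $\mu_0$, $R$, $\lambda$ and $w$, which occupy $n^{O(1)}$ words regardless of the size of the set. Finding $w$ takes one minimum-cost flow computation per data point.

To evaluate the map, we need the numbers $a_B(\mu)$ and the flow $A_\mu$. The former are values of linear programs of size $n^{O(1)}$. For the latter, Lemma~\ref{lem:diffuse} with $\nu=0$ gives $\|A_\mu\|_1\le6eK$. Recall also that $\ell^{-d}\le w\le CN$. On the set $\|A\|_1\le 7eK$, the function \eqref{eq:program} is therefore $n^{-O(1)}$-strongly convex. On the same set, $A\mapsto(A/w)\sg{p/2}$ is $\frac12$-H\"older with constant $n^{O(1)}$. The ellipsoid method~\cite{GLS} thus computes $\Psi(\mu)$ to any fixed accuracy in time $n^{O(1)}$.

\subsection{Random Cuts}

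The data structure is built from cuts that divide the data evenly and rarely separate nearby points.

\begin{lemma}\label{lem:cut}
Let $X_n$ be $\cZ_n$ or $\cG_n$, let $P\subset X_n$ be finite with $|P|\ge2$, and let $\beta\in(0,1)$. Let $R$ be the least radius of a closed ball that is centered in $P$ and contains more than half of $P$. If $R\ge C\beta^{-2}(\log\log n)\,r$, then there is a random partition of $X_n$ into two parts such that
\begin{enumerate}
\item each part contains at least $c|P|$ points of $P$; and
\item any two points of $X_n$ at distance at most $r$ are separated with probability at most $\beta$.
\end{enumerate}
The partition can be sampled in expected polynomial time. It can be stored in $n^{O(1)}$ words and evaluated in time $O_\beta(n^{O(1)})$.
\end{lemma}
\begin{proof}
Let $P'$ be the set of points of $P$ in a ball that attains $R$, and let $\pi$ be uniform on $P'$.

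Suppose that $\E\|\mu-\nu\|<R/8$. By Markov's inequality, some $\mu_1\in P'$ has at least half of $P'$ within distance $R/4$. Cut along the ball about $\mu_1$ whose radius is uniform in $[R/4,R/2]$. It contains at least a quarter of $P$, and by the minimality of $R$ it contains at most half. Points at distance at most $r$ are separated with probability at most $4r/R$.

Suppose instead that $\E\|\mu-\nu\|\ge R/8$. Proposition~\ref{prop:ball}, with $\delta=1/64$, gives a random map with $\|\Psi\|\le C$ and $\E\|\Psi(\mu)-\Psi(\nu)\|\ge c$. Let $\widetilde\Psi$ be a computed approximation with error at most $\xi$. Cut according to the sign of $\langle G,(\widetilde\Psi(\mu),1)\rangle$, where $G$ is a standard Gaussian vector.

Such a cut separates two vectors with probability proportional to the angle between them. The angle between $(y,1)$ and $(y',1)$ is at most $\|y-y'\|$, and is at least $c\|y-y'\|$ when $\|y\|,\|y'\|\le C$. For $\xi$ below a small constant, two independent points of $P'$ are therefore separated with probability at least some $c_1>0$ depending only on $d$. The smaller side thus contains a fraction at least $c_1/2$ of $P'$ in expectation, and a fraction at least $c_1/4$ with probability at least $c_1/4$.

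Resample $\Psi$ and $G$ until this happens. Then (1) holds. Conditioning increases probabilities by a factor of at most $4/c_1$, so points at distance at most $r$ are separated with probability at most
\[
C\big(\sqrt{(\log\log n)\,r/R}+\xi\big).
\]
This is at most $\beta$ if $\xi$ is a small multiple of $\beta$ and the constant in the hypothesis is large.
\end{proof}

\subsection{The Data Structure}

\begin{theorem}\label{thm:search}
Let $X_n$ be $\cD_n$, $\cZ_n$ or $\cG_n$, and let $\epsilon\in(0,1)$. For $m$ points of $X_n$, the $\alpha$-approximate near neighbor problem with
\[
\alpha=C\epsilon^{-2}\log\log n
\]
can be solved with space $O_\epsilon(m^{1+\epsilon}n^{O(1)})$, query time $O_\epsilon(m^{\epsilon}n^{O(1)})$, and expected polynomial preprocessing time. The exponents of $n$ depend only on $d$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:reflect}, we may assume that $X_n$ is $\cZ_n$ or $\cG_n$. Fix $\beta\in(0,\frac12)$, and let $R_0=C\beta^{-2}(\log\log n)\,r$ be the threshold in Lemma~\ref{lem:cut}. We build a random tree whose nodes carry subsets of the data, with the whole data set at the root.

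A node carrying at most one point is a leaf. There the query returns the stored point if it lies within distance $R_0+r$. At any other node, with set $P$, compute $R$ as in Lemma~\ref{lem:cut}.
\begin{itemize}
\item If $R<R_0$, store the center $\mu_0$ of the corresponding ball, and create one child carrying the points of $P$ outside that ball. A query within distance $R+r$ of $\mu_0$ returns $\mu_0$. Any other query has no point of the ball within distance $r$, and moves to the child.
\item If $R\ge R_0$, sample a partition from Lemma~\ref{lem:cut}, and create one child for each part. A query moves to the child whose part contains it.
\end{itemize}

Set sizes decrease by a constant factor at every step. The depth is therefore at most $C_1\log m$, where $C_1\ge1$ depends only on $d$, and the tree has $O(m)$ nodes. Every returned point lies within distance $R_0+r$ of the query.

Fix a query and a data point within distance $r$ of it. The search returns a point unless some partition separates these two. It therefore succeeds with probability at least
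\[
(1-\beta)^{C_1\log m}\ge m^{-2C_1\beta}.
\]
Take $\beta=\epsilon/(4C_1)$, and use $\lceil2m^{\epsilon/2}\rceil$ independent trees. All of them fail with probability at most $e^{-2}<\frac13$. Each node needs $n^{O(1)}$ words and $O_\epsilon(n^{O(1)})$ query time, which gives the stated bounds.
\end{proof}

\section{Conclusion}

The logarithmic loss of quadtree methods comes from paying separately for each scale. Once the mean transport density of the data is known, the number of scales only determines the range of densities that must be resolved, and the cost is the logarithm of this range. This gives feature maps of average distortion $O(\log\log n)$ for persistence diagrams, their discrete paths, and the earth mover's distance in fixed dimension, together with near neighbor search within the same factor. Several questions remain.

\begin{itemize}
\item \textbf{Constant distortion.} Can the bound in Theorem~\ref{thm:main} be made independent of $n$ for persistence diagrams? Our argument is the same in every dimension and makes no use of planarity.

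\item \textbf{Faster features.} Evaluating $\Psi$ requires convex programs on a grid of side $O(n^3)$. Can features of the same quality be computed in time nearly linear in $n$?

\item \textbf{Other Wasserstein distances.} We used the linear structure that is special to the exponent $1$. Is there a comparable result for the partial $2$-Wasserstein distance?
\end{itemize}

\appendix
\section{Notation}

\begin{center}
\begin{tabular}{ll}\toprule
$\cD_n$, $\cZ_n$, $\cG_n$ & virtual diagrams, sums of dipoles, measures on the grid\\
$\T$, $\ell$, $N$ & discrete torus, its side $3\cdot2^N$, and the scale parameter\\
$\bB$ & unit ball of $\cF(\T)$\\
$F_\mu$, $A_\mu$ & optimal flow and regularized flow of $\mu$\\
$a_B$, $M_\mu$ & local seminorm on a box, and its maximal function\\
$\pi$, $w$ & data distribution and its weight\\
$y_\mu$, $z_\mu$ & diffuse and concentrated features\\
$n$, $m$ & size of one diagram, and size of the data set\\ \bottomrule
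\end{tabular}
\end{center}

\end{document}
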